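# A Margulis lemma for birational maps and the gap in the dynamical spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dynamical degrees of the rational self-maps of a projective variety in characteristic zero do not accumulate at 1. For rationally connected varieties the gap depends only on the dimension. This covers the Cremona groups of all ranks and smooth cubic fourfolds. The result follows from a Margulis lemma: a group generated by birational maps that almost preserve a polarization acts by pseudo-automorphisms along a tower of fibrations with bounded fibres. As an application we extend the Dinh–Sibony theorem on commuting automorphisms to birational maps.

## 1. Introduction

Let $f$ be a dominant rational self-map of a projective variety $X$ of dimension $d$, and let $H$ be ample. The dynamical degrees of $f$ are
$$\lambda_i(f)=\lim_{n\to\infty}\big(((f^n)^*H)^i\cdot H^{d-i}\big)^{1/n},$$
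where the intersections are computed on the graph of $f^n$.

Böhning, von Bothmer and Sosna [BBS] proposed the dynamical degrees of the elements of $\mathrm{Bir}(X)$ as a birational invariant of $X$, with cubic fourfolds and $\mathbb P^4$ in mind. One feature they single out is "the smallest gap in the spectrum after 1, if there is any". Xie [Xi, §1.6] asks whether there is a gap depending only on the dimension.

The best previous results are the following.

* For birational maps of surfaces, either $\lambda_1=1$ or $\lambda_1$ is at least Lehmer's number (Blanc–Cantat [BC], McMullen [Mc]).
* In any dimension, Xie [Xi] proved that dynamical degrees are lower semicontinuous. He deduced a gap within each algebraic family, for example for self-maps of $\mathbb P^d$ of degree at most $D$. This gap depends on $D$.
* Hu [Hu] proved that $\lambda_1=1$ forces polynomially bounded degree growth.

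To my knowledge the existence of a gap was open already for $\mathrm{Bir}(\mathbb P^3)$. Kronecker's theorem on algebraic integers does not apply directly, since dynamical degrees of birational maps can be transcendental [BDJK].

We write MRC quotient for the maximal rationally connected quotient.

**Theorem A (gap).** *For all $d,\rho$ there is $\varepsilon=\varepsilon(d,\rho)>0$ with the following property. Let $X$ be a projective variety of dimension $d$ over an algebraically closed field of characteristic zero. Suppose its MRC quotient has a smooth projective model of Picard number at most $\rho$. Then no dynamical degree of a dominant rational self-map of $X$ lies in $(1,1+\varepsilon)$.*

*In particular every variety has a gap, and all rationally connected varieties of dimension $d$ have a common gap.*

The dependence on $d$ is necessary: the map $(x_1,\dots,x_d)\mapsto(x_2,\dots,x_d,x_1+x_2^2)$ has $\lambda_1=2^{1/(d-1)}$.

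Let $\alpha$ be a nef and big $\mathbb Q$-divisor on a birational model of $X$. Call $f\in \mathrm{Bir}(X)$ *$\delta$-small for $\alpha$* if both divisors $(1+\delta)\alpha-(f^{\pm1})^*\alpha$ are pseudo-effective on a common resolution.

**Theorem B (Margulis lemma).** *For every $d$ there are $\delta>0$ and $r$ with the following property. Let $X$ be a complex projective variety of dimension at most $d$. Let $\Gamma\subset\mathrm{Bir}(X)$ be generated by elements that are $\delta$-small for one nef and big $\alpha$. Then there is a $\Gamma$-equivariant tower of rational fibrations*
$$X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_m=R$$
*ending at the MRC quotient, such that for each $j<m$:*

1. *the geometric generic fibre of $X_j\dashrightarrow X_{j+1}$ has a $\mathbb Q$-factorial rationally connected model $Y_j$ of degree at most $r$ in some projective space;*
2. *the elements of $\Gamma$, lifted to this fibre, are twisted pseudo-automorphisms of $Y_j$, and all their eigenvalues on $N^1(Y_j)$ are roots of unity.*

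*Moreover $\lambda_1(f)=\lambda_1(f_R)$ for every $f\in\Gamma$, where $f_R$ is the induced map of $R$, and $\lambda_1(f_R)=1$ if $R$ is a point.*

Here "twisted" means that the maps may act nontrivially on the ground field of the fibre. By Lemma 6.1, Theorem B also gives a structure theorem for every birational map with $\lambda_1=1$.

Dinh and Sibony [DS] proved that an abelian group of automorphisms of a compact Kähler $d$-fold, all of whose nontrivial elements have positive entropy, is free of rank at most $d-1$. The gap allows us to prove this for birational maps.

**Theorem C.** *Let $X$ be a complex projective variety of dimension $d\ge1$ and let $\Gamma\subset\mathrm{Bir}(X)$ be abelian. Then $\Gamma_0=\{f\in\Gamma:\lambda_1(f)=1\}$ is a subgroup, and $\Gamma/\Gamma_0$ is free abelian of rank at most $d-1$.*

The bound is attained by the monomial maps defined by the units of a totally real field of degree $d$.

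Our constants are not explicit. We do not treat positive characteristic, and we do not remove the dependence on $\rho$. The proof reduces Xie's uniform question in characteristic zero to non-uniruled varieties.

**Outline.** If $\lambda_1(f)$ is close to 1, averaging produces a polarization $\alpha$ for which $f$ is small. As in the Noether–Fano method, we scale $\alpha$ so that $K+\alpha$ is pseudo-effective but not big. This gives a Fano type fibration. Either its translates generate an invariant fibration, or $X$ is connected by curves on which $K+\alpha$ is almost trivial. In the second case we show that $X$ has a bounded model, on which a log discrepancy function is almost invariant. A pigeonhole argument then finds an exactly invariant set of divisors.

The boundedness proof adapts the towers of Fano fibrations used in [BDS] and [Bi3] to pairs that are only approximately Calabi–Yau. The use of boundedness of Fano varieties to study birational groups goes back to Prokhorov and Shramov [PS].

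## 2. Conventions and quoted results

The ground field $k$ is abstractly isomorphic to $\mathbb C$. This includes the algebraic closure of the function field of a complex variety. Divisors have rational coefficients except in §7, and $\sim$ denotes $\mathbb Q$-linear equivalence.

### 2.1. b-divisors

A *model* of $X$ is a normal projective variety $Y$ with an identification $k(Y)=k(X)$. We identify prime divisors on models with their valuations $\mathrm{ord}_E$. The set of prime divisors on $Y$ is denoted $\mathcal P(Y)$.

A *b-divisor* $D$ is a function $E\mapsto D(E)\in\mathbb Q$ whose trace $D_Y=\sum_{E\in\mathcal P(Y)}D(E)E$ is a finite sum on each model. The symbol $\le$ compares coefficients. A $\mathbb Q$-Cartier divisor $G$ on a model defines, by pullback, a *Cartier* b-divisor $\overline G$. For Cartier b-divisors, $\alpha\preceq\beta$ means that $\beta-\alpha$ is pseudo-effective on a model where both are defined.

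Let $K$ be the b-divisor of a rational top form. Log discrepancies are given by
$$a(E;Y,\Theta)=1+K(E)-\overline{K_Y+\Theta}\,(E).$$
An *$\epsilon$-boundary* is a b-divisor with finite support and coefficients in $[0,1-\epsilon]$.

A *quotient* $X\dashrightarrow Z$ is given by a subfield $k(Z)\supset k$ that is algebraically closed in $k(X)$. We write $K^Z$ for its canonical b-divisor. The restriction of $\mathrm{ord}_E$ to $k(Z)$ is either trivial, in which case $E$ is *horizontal*, or equal to $m_E\,\mathrm{ord}_F$ for a prime divisor $F$ over $Z$ and an integer $m_E\ge1$. In the latter case we write $E|F$.

Let $\mathcal G(X)$ be the group of field automorphisms $g$ of $k(X)$ with $g(k)=k$. These are the twisted birational maps; compare [AX]. A birational map $f$ gives the element $g=f^*$. The group acts on models, prime divisors, quotients and b-divisors by transport of structure. It preserves intersection numbers, positivity and the class of $K$.

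An element $g\in\mathcal G(X)$ is *$\delta$-small* for $\alpha$ if $g^{\pm1}\alpha\preceq(1+\delta)\alpha$. It is a *twisted pseudo-automorphism* of $Y$ if it permutes $\mathcal P(Y)$.

### 2.2. Polarized models

A *polarized model of degree $\le r$* is a model $W$ with a very ample divisor $H$ such that $H^d\le r$. Put $\deg D=D\cdot H^{d-1}$. We use four elementary facts.

* **(P1)** Every $D\ge0$ satisfies $D\le D'$ for some $\mathbb Q$-Cartier $D'\sim(\deg D)H$. To see this, use a finite linear projection to $\mathbb P^d$.
* **(P2)** We have $\deg(-K_W)\le(d+1)r$, by adjunction on a curve section.
* **(P3)** The singular locus lies in an effective Cartier divisor of degree $\le r^2$. To see this, project $W$ finitely and birationally onto a hypersurface and take a partial derivative of its equation.
* **(P4)** The Picard number of $W$ is bounded in terms of $d,r$, because $W$ lies in a bounded family.

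### 2.3. Quoted results

**(MMP)** [BCHM] Let $(X,B)$ be a $\mathbb Q$-factorial projective klt pair.

* If $B$ is big over $V$ and $K_X+B$ is pseudo-effective over $V$, there is a $\mathbb Q$-factorial minimal model over $V$. Its log canonical divisor is semiample over $V$.
* If $B$ is big and $K_X+B$ is pseudo-effective, the least $t\geq 0$ with $K_X+tB$ pseudo-effective is rational.
* Any finite set of exceptional divisors of log discrepancy $\le1$ is the set of exceptional divisors of a $\mathbb Q$-factorial model $Y\to X$.

**(WP)** Weak positivity [BP, §4]. Let $X\to Z$ be a surjective morphism of smooth projective varieties with connected fibres, and let $(X,B)$ be klt. If $K_X+B$ is $\mathbb Q$-linearly equivalent to an effective divisor on the generic fibre, then $K_{X/Z}+B$ is pseudo-effective.

The next three results are due to Birkar.

**(B1)** [Bi1, Theorem 1.8], combined with (P1). Let $(W,H)$ have dimension $\le d$ and degree $\le r$. Let $(W,B)$ be $\epsilon$-lc with $\deg B\le r$. There is $C=C(d,r,\epsilon)$ such that
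$$\overline G(E)\le C\deg(G)\,a(E;W,B)$$
for every $E$ and every effective $\mathbb Q$-Cartier $G$.

**(B2)** [Bi2, Theorems 1.2 and 1.3]. Let $(W,\Theta)$ be a projective $\epsilon$-lc pair of dimension $\le d$. Let $h:W\to V$ be a contraction, where $(V,H_V)$ has degree $\le r$. Assume that $-K_W$ is big over $V$ and that $K_W+\Theta\sim t\,h^*H_V$ with $0\le t<1/2$. Then $W$ has a polarization of degree $\le r'$ with $\deg h^*H_V\le r'$, where $r'=r'(d,r,\epsilon)$.

Here $h$ may be birational or constant. The bound on $\deg h^*H_V$ is the log boundedness statement of [Bi2], applied after adding to $\Theta$ one half of a general member of $h^*|H_V|$.

**(B3)** [Bi3, Theorem 1.1]. Let $(Y,B)$ be $\epsilon$-lc of dimension $\le d$. Let $\pi:Y\to Z$ be a contraction with $K_Y+B\sim\pi^*L$ and $-K_Y$ big over $Z$. Then the generalised pair on $Z$ given by the canonical bundle formula is generalised $4\kappa$-lc, for a rational $\kappa=\kappa(d,\epsilon)>0$.

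We use (B3) when $Z$ is projective and $L$ is ample. On a high resolution of $Z$, the sum of the moduli part and $L$ is then nef and big. By Kodaira's lemma it has an effective representative whose addition to the discriminant at most halves log discrepancies. Pushing forward gives a pair $(Z,\Lambda)$ with $\Lambda\geq 0$ and
$$K_Z+\Lambda\sim2L,\qquad 2\kappa\le a(F;Z,\Lambda)\le \frac{a(E;Y,B)}{m_E}\quad\text{whenever }E|F. \tag{2.1}$$
The last inequality comes from the definition of the discriminant by log canonical thresholds.

Finally, a smooth projective variety is uniruled if and only if its canonical class is not pseudo-effective [BDPP]. The MRC quotient is not uniruled, and a composition of rationally connected fibrations has rationally connected general fibres [GHS].

## 3. Curve classes

A *curve class* on $X$ is a function $c$ from prime divisors over $X$ to $\mathbb Z_{\ge0}$ with two properties:

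* its support lies in $\mathcal P(Y)$ for some model $Y$, which is then said to *carry* $c$;
* $\sum_E c(E)\,\mathrm{ord}_E(\varphi)=0$ for every $\varphi\in k(X)^*$.

For a b-divisor $D$ put $D\cdot c=\sum_E D(E)c(E)$. Note that $K\cdot c$ is an integer. If a smooth model $Y$ carries $c$, then $D\cdot c$ depends only on the linear equivalence class of $D_Y$. It is nonnegative if $D_Y$ is pseudo-effective, and positive if $D_Y$ is big and $c\ne0$.

The *field of constants* of $c$ is
$$k(c)=\{\varphi\in k(X):\mathrm{ord}_E\varphi\ge0\text{ whenever }c(E)>0\}.$$
The second axiom shows that this ring is a field. It is an intersection of valuation rings, so it is algebraically closed in $k(X)$. A set $\mathcal C$ of curve classes is *connecting* if $\bigcap_{c\in\mathcal C}k(c)=k$. By transcendence degree, a connecting set has a finite connecting subset.

For a quotient $\pi:X\dashrightarrow Z$ define
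$$c^Z(F)=\sum_{E|F}m_E\,c(E).$$
This is a curve class on $Z$, since a surjective morphism maps only finitely many prime divisors into codimension at least two. We have $k(c^Z)=k(c)\cap k(Z)$, and $D\cdot c^Z=\pi^*D\cdot c$ for Cartier $D$.

Call $c$ *negative* if $K^Z\cdot c^Z<0$ for every quotient $Z$ with $c^Z\neq0$, including $Z=X$. Negativity is preserved by $\mathcal G(X)$. Both negativity and the connecting property pass to quotients.

**Lemma 3.1.** *There is $r_0=r_0(d)$ with the following property. Let $X$ be smooth projective of dimension $\le d$. Let $\alpha$ be nef and big on $X$, with $K_X+\alpha$ pseudo-effective but not big. Then there is a negative curve class $c_0$ with*
$$(K+\overline\alpha)\cdot c_0=0,\qquad 0<\overline\alpha\cdot c_0\le r_0 .$$

*Proof.* By Kodaira's lemma choose an effective $B_X\sim\alpha$ of multiplicity $\le1/4$ at every point. Then $(X,4B_X)$ is lc [La, 9.5.13], so
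$$a(E;X,B_X)\ge\tfrac34\,a(E;X,0)\quad\text{for all }E.\tag{3.1}$$

Let $Y$ be a minimal model of $(X,B_X)$, and let $\Phi$ be a general fibre of the fibration defined by $K_Y+B_Y$. Then $\dim\Phi\ge1$, the pair $(\Phi,B_\Phi)$ is $3/4$-lc, and $-K_\Phi\sim B_\Phi$ is big. By (B2), $\Phi$ has a polarization of bounded degree. Let $C\subset\Phi$ be a general curve section. It lies in $\Phi_{\rm reg}\subset Y_{\rm reg}$.

Put $c_0(E)=E\cdot C$ for $E\in\mathcal P(Y)$, and $c_0(E)=0$ otherwise. These integers are nonnegative, because $\mathcal O(E)|_{\Phi_{\rm reg}}$ has a nonzero section. If $E\supset\Phi$, such a section comes from the initial term of the equation of $E$ along $\Phi_{\rm reg}$, whose normal bundle is trivial. Thus $c_0$ is a curve class. Since $Y$ extracts no divisor over $X$,
$$\overline\alpha\cdot c_0=B_Y\cdot C=-K_\Phi\cdot C=-K\cdot c_0 .$$
This number is positive, and it is bounded by (P2).

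Now let $Z$ be a quotient with $c_0^Z\ne0$. Choose smooth models with a morphism $h:X'\to Z$, such that $X'$ dominates $X$ and $Y$, and $Z$ carries $c_0^Z$. On $X'$ write $\alpha\sim h^*A+B'$, with $A$ small and ample and $(X',B')$ klt. The divisor $K_{X'}+\alpha$ is equivalent to an effective one by (MMP). So (WP) gives
$$0\le(K_{X'/Z}+B')\cdot c_0=-K^Z\cdot c_0^Z-A\cdot c_0^Z .$$
Hence $K^Z\cdot c_0^Z<0$. ∎

## 4. A boundedness theorem

**Lemma 4.1.** *Given $d,r,\epsilon$, there are $\theta_0\in(0,1]$ and $C$ with the following property. Let $(W,H)$ be a $\mathbb Q$-factorial $\epsilon$-lc polarized model of dimension $\le d$ and degree $\le r$. Let $B$ be an $\epsilon$-boundary, and let $\Delta\sim K+B$ be an effective b-divisor with $\deg\Delta_W\le\theta_0$. Then $(W,B_W)$ is $\epsilon/4$-lc. Moreover, for all $E$ and all effective $G$ on $W$,*
$$\overline G(E)\le C\deg(G)\,a(E;W,B_W),\qquad a(E;W,B_W)\le1-B(E)+\Delta(E).$$

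*Proof.* The b-divisor $K+B-\Delta$ is $\mathbb Q$-principal, so it is the pullback of its trace. Therefore
$$a(E;W,B_W)+\overline{\Delta_W}(E)=1-B(E)+\Delta(E)\ge\epsilon .$$
This gives the last inequality of the lemma.

By (B1) for $(W,0)$, we have $\overline{\Delta_W}(E)\le t\,a(E;W,0)$, where $t=C_0\theta_0$ and $C_0=C_0(d,r,\epsilon)$. Take $\theta_0$ so small that $t\le1$. The display then gives
$$a_1(E):=a\big(E;W,\tfrac1{1+t}B_W\big)\ge\epsilon/2 .$$
By (P2), $\deg B_W\le1+(d+1)r$. A second application of (B1) gives $\overline G(E)\le C_1\deg(G)\,a_1(E)$, with $C_1$ independent of $t$. Taking $G=B_W$, we obtain for small $\theta_0$
$$a(E;W,B_W)\ge a_1(E)-t\,\overline{B_W}(E)\ge a_1(E)/2.$$
The lemma follows with $C=2C_1$. ∎

**Proposition 4.2.** *Given $d$ and $\epsilon\in(0,1)$, there is $r$ such that for every $\theta>0$ there is $\eta=\eta(d,\epsilon,\theta)>0$ with the following property.*

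*Let $1\le\dim X\le d$. Let $B$ be an $\epsilon$-boundary such that $K+B$ is equivalent to an effective b-divisor. Let $\mathcal C$ be a finite connecting set of negative curve classes with $(K+B)\cdot c\le\eta$ for all $c\in\mathcal C$. Then $X$ has a $\mathbb Q$-factorial $\epsilon/2$-lc polarized model $(W,H)$ of degree $\le r$ with*
$$\deg(K_W+B_W)\le\theta .$$

It is essential that $r$ does not depend on $\theta$.

*Proof.* We use induction on $d$.

**Step 1. Reduction.** We show that it suffices to treat the following case:

> $(*)$ $X$ is smooth, carries $\mathcal C$ and contains the components of $B$. The pair $(X,B_X)$ is log smooth, and the coefficients of any two components that meet have sum $<1$. The divisor $B_X$ is big, and $K_X+B_X$ is pseudo-effective but not big.

Such a pair is terminal [KM, 2.31].

In general, choose a smooth model $X$ carrying $\mathcal C$ on which the components of $B$ are smooth and disjoint. Put $B'=B+\gamma A$, with $A$ a general very ample divisor and $\gamma>0$ small. Then $(K+B')\cdot c\le2\eta$ on $\mathcal C$.

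Let $t\le1$ be the pseudo-effective threshold of $K_X+tB'_X$. A nonzero $c\in\mathcal C$ has $K\cdot c\le-1$. Hence $t>0$, and
$$0\le(K+tB')\cdot c=t(K+B')\cdot c+(1-t)K\cdot c\le2\eta-(1-t).$$
So $1-t\le2\eta$. The $\epsilon$-boundary $tB'$ satisfies $(*)$ and the hypotheses with $2\eta$ in place of $\eta$.

Suppose that $W$ has degree $\le r$ and $\deg(K_W+tB'_W)\le\min(1,\theta/2)$. By (P2),
$$\deg(K_W+B_W)\le\theta/2+(t^{-1}-1)(1+(d+1)r).$$
This is at most $\theta$ for small $\eta$. So we may assume $(*)$.

**Step 2. A boundary on the base.** Let $Y$ be a minimal model of $(X,B_X)$. There is a contraction $\pi:Y\to Z$ with $\dim Z<\dim X$ and $K_Y+B_Y\sim\pi^*L$, where $L\ge0$ is ample. Since $B_Y$ is big, $-K_Y$ is big over $Z$. If $Z$ is a point, take $W=Y$ and apply (B2). This includes the case $d=1$. From now on $\dim Z\ge1$.

Put $N=K+B-\overline{K_Y+B_Y}$, so that
$$N(E)=a(E;Y,B_Y)-1+B(E)\ge0.$$
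This coefficient vanishes on $\mathcal P(Y)$. By terminality, it is positive for divisors exceptional over $X$. For $F$ over $Z$ define
$$\nu(F)=\min_{E|F}N(E)/m_E .$$
The minimum is attained on any log resolution $\widetilde X$ of $(X,B_X)$ that dominates $Y$ and maps to a model of $Z$ containing $F$. Indeed, $(\widetilde X,B_{\widetilde X})$ is again terminal, so $N\ge\overline{N_{\widetilde X}}$.

Take $\kappa$ and $\Lambda$ as in (2.1), and write $b(F)=a(F;Z,\Lambda)$. By (2.1), $\nu\ge b-1$. Also $\nu=0$ on $\mathcal P(Z)$. Define
$$N^\flat=\max\{b-1,\ \min(\nu,\kappa)\},\qquad B^\flat=1-b+N^\flat .$$
Then
$$\min(\nu,\kappa)\le N^\flat\le\nu,\qquad 0\le B^\flat\le1-\kappa. \tag{4.1}$$

The trace of $B^\flat$ on $Z$ is $\Lambda$. If $B^\flat(F)>0$, then $b(F)<1+\kappa$. Since $(Z,\Lambda)$ is $2\kappa$-lc, only finitely many exceptional $F$ satisfy this inequality [KM, 2.36]. Hence $B^\flat$ is a $\kappa$-boundary. By construction,
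$$K^Z+B^\flat=\overline{K_Z+\Lambda}+N^\flat\sim2\overline L+N^\flat\ge0.$$
For $c\in\mathcal C$, the inequality $N^\flat\le\nu$ gives
$$(K^Z+B^\flat)\cdot c^Z\le(2\pi^*\overline L+N)\cdot c\le2(K+B)\cdot c\le2\eta .$$

**Step 3. Induction.** Let $r_1$ be the constant of the proposition for $(d-1,\kappa)$. Let $\theta_1<\min(\kappa,1/2)$ be a small positive rational number, to be chosen in terms of $d,\epsilon,\theta$. For small $\eta$, induction gives a $\mathbb Q$-factorial $\kappa/2$-lc polarized model $(V,H_V)$ of $Z$ of degree $\le r_1$ with
$$\deg(2\overline L+N^\flat)_V\le\theta_1 .$$
Each coefficient of $N^\flat_V$ is then less than $\kappa$. By (4.1),
$$N^\flat(F)=\nu(F)\quad\text{for all }F\in\mathcal P(V). \tag{4.2}$$

By (P1), choose $G\sim\theta_1H_V$ with $G\ge(\overline L+N^\flat)_V$. For small $\theta_1$, Lemma 4.1 gives
$$\overline G(F)\le C\theta_1r_1\big(b(F)+2\overline L(F)\big)\le\tfrac13\big(b(F)+\overline L(F)\big)$$
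for all $F$ over $Z$. Put $\Delta=\pi^*\overline L+N\sim K+B$ and
$$a(E)=1-B(E)+\Delta(E)=a(E;Y,B_Y)+(\pi^*\overline L)(E)\ge\epsilon .$$
By (2.1) we conclude that
$$(\pi^*\overline G)(E)\le a(E)/3\quad\text{for all }E. \tag{4.3}$$

**Step 4. A Fano type fibration over $V$.** Choose a smooth $\widetilde X$ dominating $X$ and $Y$, with a morphism $h:\widetilde X\to V$, such that $B_{\widetilde X}+\Delta_{\widetilde X}+h^*G$ has simple normal crossing support. Write
$$h^*G-\Delta_{\widetilde X}=P-Q,$$
with $P,Q$ effective and without common components. For small $\gamma>0$ put $\Theta=B_{\widetilde X}+P+\gamma Q$. Then
$$K_{\widetilde X}+\Theta\sim h^*G+(1+\gamma)Q .$$

On a component $E$ of $P$, the coefficient of $\Theta$ is $1-a(E)+(h^*G)(E)$. By (4.3) this is at most $1-2\epsilon/3$. So $(\widetilde X,\Theta)$ is $\epsilon/2$-lc.

The horizontal parts of $Q$ and $N_{\widetilde X}$ agree. Hence the support of $\Theta$ contains every horizontal component of the pullback of $B_X$. Thus $\Theta$ is big over $V$.

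We claim that $h_*\mathcal O(nQ)=\mathcal O_V$ for divisible $n>0$. A local section $\varphi$ has no pole along any horizontal divisor of $Y$, so $\varphi\in k(Z)$. Let $F\in\mathcal P(V)$. By (4.2), some $E|F$ on $\widetilde X$ satisfies
$$\Delta(E)=m_E\big(\overline L(F)+N^\flat(F)\big)\le m_E\,G(F).$$
This $E$ is not a component of $Q$. So $\varphi$ has no pole along any $F$ meeting its domain, and the claim follows from normality of $V$.

Let $h_W:W\to V$ be a minimal model of $(\widetilde X,\Theta)$ over $V$. The divisor $Q_W$ is semiample over $V$. By the claim, the relative sections of its divisible multiples are generated by $1$. Hence $Q_W=0$, and
$$K_W+\Theta_W\sim\theta_1h_W^*H_V .$$
The variety $W$ is $\mathbb Q$-factorial, the pair $(W,\Theta_W)$ is $\epsilon/2$-lc, and $-K_W$ is big over $V$. By (B2), $W$ has a polarization of degree $\le r$ with $\deg h_W^*H_V\le r$, where $r$ depends only on $d,r_1,\epsilon$. Since $B_W\le\Theta_W$, we get $\deg(K_W+B_W)\le\theta_1r$. It remains to require $\theta_1\le\theta/r$. ∎

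## 5. Groups with no invariant uniruled fibration

**Proposition 5.1.** *For every $d$ there are $\delta>0$ and $r$ with the following property. Let $X$ be uniruled of dimension $\le d$. Let $\Gamma\subset\mathcal G(X)$ be generated by elements that are $\delta$-small for a nef and big Cartier b-divisor $\alpha$. Assume that no $\Gamma$-invariant quotient $Z$ with $0<\dim Z<\dim X$ has uniruled geometric generic fibre.*

*Then $X$ is rationally connected. It has a $\mathbb Q$-factorial polarized model $Y$ of degree $\le r$ on which $\Gamma$ acts by twisted pseudo-automorphisms. All eigenvalues of elements of $\Gamma$ on $N^1(Y)$ are roots of unity.*

*Proof.* Let $S$ be a symmetric generating set of $\delta$-small elements, containing $1$. We will choose small positive rational numbers $\tau,\theta,\delta$, in this order, depending only on $d$.

Take $X$ smooth with $\alpha$ defined on it. Rescale $\alpha$ so that $K_X+\alpha_X$ is pseudo-effective but not big. We may assume that $\alpha=\overline{B_X}$, with $B_X$ as in (3.1). Extend $B_X$ by zero to a $1/2$-boundary $B$. Then $B\le\alpha$.

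**Step 1. A connecting set.** Take $c_0$ from Lemma 3.1, and put
$$k_j=\bigcap_{g\in S^j}k(gc_0).$$
These fields decrease and are algebraically closed in $k(X)$. Hence $k_j=k_{j+1}$ for some $j\le d$. Since $k_{j+1}=\bigcap_{s\in S}sk_j$, the field $k_j$ is $\Gamma$-invariant.

Let $h:X\dashrightarrow Z$ be the corresponding quotient. Then $c_0^Z=0$, and in particular $\dim Z<\dim X$. Its geometric generic fibre is uniruled. Otherwise, on a high smooth model, $K+\frac12\alpha+h^*A$ would be big for $A$ sufficiently ample, whereas its degree on $c_0$ is $-\frac12\alpha\cdot c_0<0$.

By hypothesis $Z$ is a point. So there is a finite connecting set $\mathcal C\subset\{gc_0:g\in S^d\}$ of negative classes. Consequently no quotient of positive dimension has pseudo-effective canonical class. Thus $X$ is rationally connected.

For $c=gc_0\in\mathcal C$ we have $K\cdot c=K\cdot c_0$ and $\alpha\cdot c\le(1+\delta)^d\alpha\cdot c_0$. Therefore
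$$(K+B)\cdot c\le(K+\alpha)\cdot c\le\big((1+\delta)^d-1\big)r_0 . \tag{5.1}$$

**Step 2. A bounded model.** Choose an effective $D\sim K_X+B_X$, and put
$$\Delta=\overline D+K+B-\overline{K_X+B_X}\sim K+B.$$
This b-divisor is effective. By (3.1), $\Delta(E)\ge1/2$ when $E$ is exceptional over $X$.

Let $r_1$ be the constant of Proposition 4.2 for $(d,1/2)$. Let $C,\theta_0$ be the constants of Lemma 4.1 for $(d,r_1,1/4)$, and take $\theta<\min(\theta_0,1/2)$. If $\delta$ is small in terms of $\theta$, then (5.1) and Proposition 4.2 give a $\mathbb Q$-factorial $1/4$-lc polarized model $(W,H)$ of degree $\le r_1$ with $\deg\Delta_W\le\theta$.

Since $\theta<1/2$, we have $\mathcal P(W)\subset\mathcal P(X)$, so $\alpha_W=B_W$. By (P2), $\deg B_W\le r_2:=1+(d+1)r_1$.

Write $a_W(E)=a(E;W,B_W)$, and set
$$\Delta_0=\Delta+\alpha-B\sim K+\alpha,\qquad u(E)=1+\Delta_0(E).$$
The b-divisor $\Delta_0$ is effective, and $u\le1+\theta$ on $\mathcal P(W)$. Lemma 4.1 gives, for all $E$ and all effective $G$ on $W$,
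$$a_W(E)\ge\tfrac1{16},\qquad\overline G(E)\le C\deg(G)\,a_W(E),\qquad a_W(E)+\alpha(E)\le u(E). \tag{5.2}$$

**Step 3. The function $u$ is almost invariant.** Let $s\in S$. The Cartier b-divisor $(1+2\delta)\alpha-s\alpha$ is big, so it is equivalent to an effective one. Hence there is a b-divisor $\Delta'\ge s\Delta_0$ with $\Delta'\sim K+(1+2\delta)\alpha$. In particular $\deg\Delta'_W\le\theta+2\delta r_2$.

The b-divisor $\Delta'-\Delta_0-2\delta\alpha$ is $\mathbb Q$-principal, and its trace on $W$ is at most $\Delta'_W$. Therefore
$$s\Delta_0\le\Delta'\le\Delta_0+2\delta\alpha+\overline{\Delta'_W}.$$
By (5.2), for every $E$ and every $s\in S$,
$$u(s^{-1}E)\le(1+\sigma)\,u(E),\qquad\sigma:=2\delta+C(\theta+2\delta r_2). \tag{5.3}$$

**Step 4. Few exceptional divisors have $u$ close to 1.** Let $G_0$ be as in (P3), and put $G=B_W+G_0$. Then $\deg G\le r_3:=r_2+r_1^2$. Fix $\tau\in(0,1/2)$ so that $t:=\tau(1+2r_3)$ satisfies $t<1/2$ and $Ctr_1\le1/2$. Require $\theta\le\tau$.

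Let $\mathcal E$ be the set of divisors $E$ exceptional over $W$ with $u(E)\le1+\tau$. Each $E\in\mathcal E$ satisfies $\overline G(E)\ge1/2$. Indeed, if its centre lies in the singular locus, then $\overline{G_0}(E)\ge1$. Otherwise $a(E;W,0)\ge2$, and $a_W(E)\le1+\tau$ forces $\overline{B_W}(E)\ge1/2$.

By (P1), choose $G'\sim tH$ with $G'\ge\Delta_W+2\tau G$. Put $\Theta=B_W+G'-\Delta_W$. Then
$$K_W+\Theta\sim tH,\qquad B_W+2\tau G\le\Theta\le B_W+G'.$$
By (5.2) the pair $(W,\Theta)$ is $1/32$-lc. Moreover $a(E;W,\Theta)\le1$ for every $E\in\mathcal E$.

By (MMP), any finite subset of $\mathcal E$ is the set of exceptional divisors of a $\mathbb Q$-factorial model $Y\to W$. The crepant pullback of $(W,\Theta)$ to $Y$ has effective boundary. So (B2) and (P4) show that $Y$ has degree $\le r$ and Picard number $\le\rho$, where $r,\rho$ depend only on $d$. It follows that $|\mathcal E|<\rho$.

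**Step 5. An invariant set of divisors.** Choose $\theta$ and then $\delta$ so small that
$$(1+\theta)(1+\sigma)^\rho\le1+\tau.$$
The function $u$ takes fewer than $\rho$ values in $(1+\theta,1+\tau]$. Hence there is $b=(1+\theta)(1+\sigma)^j$, with $0\le j<\rho$, such that $u$ takes no value in $(b,(1+\sigma)b]$.

By (5.3), the set $\{E:u(E)\le b\}$ is $\Gamma$-invariant. It is the union of $\mathcal P(W)$ and a subset of $\mathcal E$. So it equals $\mathcal P(Y)$ for one of the models $Y$ of Step 4.

**Step 6. Eigenvalues.** The group $\Gamma$ now acts on $\mathrm{Cl}(Y)$. Since $Y$ is $\mathbb Q$-factorial and has a rationally connected resolution, this group is finitely generated and $\mathrm{Cl}(Y)_{\mathbb R}=N^1(Y)$. The action preserves the pseudo-effective cone. As $\alpha_Y$ is big,
$$\|v\|=\inf\{x\ge0:x\alpha_Y\pm v\text{ are pseudo-effective}\}$$
is a norm. Each $s\in S$ has operator norm $\le1+\delta$.

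We use Kronecker's theorem in the following form.

> **(Kr)** There are $\mu_\rho>1$ and $M\geq 1$ such that every $T\in\mathrm{GL}_n(\mathbb Z)$ with $n\le\rho$ and spectral radius $<\mu_\rho$ satisfies $(T^M-1)^\rho=0$.

Let $\ell$ be the dimension of the space of polynomials of degree $\le M\rho$ in $\rho^2$ variables. Require $(1+\delta)^\ell<\mu_\rho$. Then the entries of $(T^M-1)^\rho$ vanish for $T$ in the image of $S^\ell$.

A standard escape argument finishes the proof. Let $I_j$ be the space of polynomials of degree $\le M\rho$ on $\mathrm{End}\,N^1(Y)$ that vanish on $S^j$. These spaces decrease, and
$$I_{j+1}=\{p:p(s\,\cdot)\in I_j\text{ for all }s\in S\}.$$
So the sequence is constant from $j=\ell$ on. Therefore $(T^M-1)^\rho$ vanishes on all of $\Gamma$. ∎

## 6. Proofs of Theorems B and A

### Proof of Theorem B

We use induction on $d$. If $X$ is not uniruled, take the tower of length zero. Otherwise, choose a $\Gamma$-invariant quotient $X\dashrightarrow Z$ of maximal dimension among those whose geometric generic fibre $X'$ is uniruled of positive dimension. The quotient to a point is one candidate.

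**The fibre.** Put $k'=\overline{\mathbb C(Z)}$, so that $k'(X')=\mathbb C(X)\otimes_{\mathbb C(Z)}k'$. Let $\Gamma'\subset\mathcal G(X')$ consist of all extensions of elements of $\Gamma$. It contains $\mathrm{Gal}(k'/\mathbb C(Z))$. Nefness, bigness and pseudo-effectivity restrict to the generic fibre. So $\Gamma'$ is generated by elements that are $\delta$-small for the restriction of $\alpha$.

Any $\Gamma'$-invariant quotient of $X'$ is Galois invariant. It therefore descends to a $\Gamma$-invariant quotient of $X$ over $Z$, with the same geometric generic fibre. By the maximality of $Z$, Proposition 5.1 applies to $(X',\Gamma')$. This gives assertions 1 and 2 for $X\dashrightarrow Z$.

In particular the degrees of the iterates of each element of $\Gamma'$ grow at most polynomially. The product formula of Dinh and Nguyên [DN] says that $\lambda_1(f)$ is the maximum of $\lambda_1(f_Z)$ and the exponential growth rate of these fibre degrees. Hence $\lambda_1(f)=\lambda_1(f_Z)$ for all $f\in\Gamma$.

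**The base.** Suppose $\dim Z>0$, and put $e=\dim X'\le d-1$. For a nef Cartier b-divisor $\beta$, choose a flat projective model $h:\widetilde X\to\widetilde Z$ of the fibration on which $\beta$ is defined. Here $\widetilde Z$ is smooth and $\widetilde X$ need not be normal. Put
$$\langle\beta\rangle=h_*(\beta^{e+1}).$$
By the projection formula and flatness, this class is independent of $\widetilde X$ and compatible with pullback to higher smooth models of $Z$. So it defines a Cartier b-divisor class on $Z$, equivariantly for $\Gamma$.

The class $\langle\beta\rangle$ is nef, since its degree on a curve $C$ is $\beta^{e+1}\cdot h^*C$. If $\beta$ is big, then $\beta\succeq h^*A$ for a small ample $A$. Then $\langle\beta\rangle\succeq(\beta|_{X'})^e\,A$, so $\langle\beta\rangle$ is big.

For nef $\beta\preceq\beta'$, the identity $\beta'^{\,e+1}-\beta^{e+1}=(\beta'-\beta)\sum_i\beta'^{\,i}\beta^{e-i}$ shows that $\langle\beta\rangle\preceq\langle\beta'\rangle$. Thus the generators of $\Gamma$ act on $Z$ by maps that are $((1+\delta)^d-1)$-small for $\langle\alpha\rangle$. For small $\delta$, induction applies to $Z$.

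The resulting tower has rationally connected fibres and ends at a non-uniruled variety. So it ends at the MRC quotient. ∎

### Two lemmas

For an ample $H$ and a nef Cartier b-divisor $\beta$, Siu's inequality [La, 2.2.15] gives
$$\beta\preceq d\,\frac{\beta\cdot H^{d-1}}{H^d}\,H. \tag{6.1}$$
Here and below we identify $H$ with $\overline H$.

**Lemma 6.1.** *If $f$ is birational and $\lambda_1(f),\lambda_1(f^{-1})<1+\delta$, then $f$ is $\delta$-small for some nef and big $\alpha$.*

*Proof.* Choose $\mu$ and a rational $q$ with $\lambda_1(f^{\pm1})<\mu<q^{-1}<1+\delta$. Put $H_n=(f^n)^*H$. By (6.1), $H_n\preceq C\mu^{|n|}H$ for some $C$. Let
$$\alpha=\sum_{|n|\le m}q^{|n|}H_n .$$
Since $H\preceq\alpha$, we have
$$(f^{\pm1})^*\alpha\preceq q^{-1}\alpha+q^mH_{\pm(m+1)}\preceq\big(q^{-1}+C\mu(q\mu)^m\big)\alpha .$$
Take $m$ large. ∎

**Lemma 6.2.** *Let $R$ be a smooth projective non-uniruled variety of Picard number $\le\rho$. Then no $f\in\mathrm{Bir}(R)$ has $1<\lambda_1(f)<\mu_\rho$.*

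*Proof.* We use Nakayama's asymptotic multiplicities $\sigma_E$ [Na, III.1 and III.5]. The number $\sigma_E(K_{R'})$ is the same on all smooth models $R'$ containing $E$. It is positive if $E$ is exceptional over $R$. So the set $\mathcal S$ of divisors where it vanishes is $\mathrm{Bir}(R)$-invariant. It has the form $\mathcal P(R)\setminus\{E_1,\dots,E_m\}$.

The class group of divisors supported on $\mathcal S$ is $\mathrm{Pic}(R)/\langle E_i\rangle$. Its quotient by its maximal divisible subgroup is $\mathrm{NS}(R)/\langle E_i\rangle$. Modulo torsion this is a lattice of rank $\le\rho$, on which $f$ acts by an automorphism $T$. If $v$ is the image of an ample $H$, then $T^nv$ is the image of the movable divisor $((f^n)^*H)_R$.

The closed movable cone meets the span of the $E_i$ only in $0$. To see this, let $D\equiv\sum(x_i^+-x_i^-)E_i$ lie in that cone, with $x_i^\pm\ge0$ and $x_i^+x_i^-=0$. By [Na, III.1.10],
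$$x_i^+=\sigma_{E_i}\Big(\sum_j x_j^+E_j\Big)=\sigma_{E_i}\Big(D+\sum_j x_j^-E_j\Big)\le x_i^- .$$
So all $x_i^+$ vanish. Then $D$ and $-D$ are both pseudo-effective, and $D\equiv0$.

By compactness, the degree of a movable class is comparable to the norm of its image in the quotient. Hence $\lambda_1(f)=\lim\|T^nv\|^{1/n}$. This is the spectral radius of $T$ on the sublattice generated by the orbit of $v$. Apply (Kr). ∎

### Proof of Theorem A

By the Lefschetz principle we may work over $\mathbb C$. The sequence $\log\lambda_i(f)$ is concave, with $\lambda_0=1$ and $\lambda_d$ the topological degree. If $f$ is not birational, then $\lambda_i(f)\ge2^{i/d}$ and we are done.

Let $f$ be birational. Then $\lambda_d=1$, and we may assume $d\geq2$. For $1\le i\le d-1$, concavity gives
$$\lambda_i^{1/(d-1)}\le\lambda_1\le\lambda_i^{d-1}.$$
So it suffices to find a gap for $\lambda_1$. Also $\lambda_1(f^{-1})=\lambda_{d-1}(f)\le\lambda_1(f)^{d-1}$.

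Let $\delta$ be as in Theorem B, and suppose $\lambda_1(f)<(1+\delta)^{1/d}$. Lemma 6.1 and Theorem B give $\lambda_1(f)=\lambda_1(f_R)$. If $R$ is a point, then $\lambda_1(f)=1$. Otherwise Lemma 6.2 shows that $\lambda_1(f)=1$ or $\lambda_1(f)\ge\mu_\rho$. ∎

## 7. Commuting maps: proof of Theorem C

We follow the Hodge index strategy of [DS]. Approximate eigenclasses replace the eigenclasses, and Theorem A replaces the integrality of the action on cohomology.

Fix an ample Cartier divisor $H$ and put $\deg g=gH\cdot H^{d-1}$. By (6.1), $gH\preceq d\deg(g)\,H$. Hence $\log(d\deg g)$ is subadditive in $g$. So $\psi=\log\lambda_1$ is subadditive on the abelian group $\Gamma$. It also satisfies $\psi(g^n)=n\psi(g)$ for $n\geq0$, and $\psi(g^{-1})\le(d-1)\psi(g)$. Thus $\Gamma_0$ is a subgroup, $\Gamma/\Gamma_0$ is torsion-free, and $\psi$ descends to it.

Let $g_1,\dots,g_r\in\Gamma$, with $r\ge1$, be independent modulo $\Gamma_0$. Identify the group they generate with $\mathbb Z^r$. The function $\psi$ extends to a convex positively homogeneous function on $\mathbb R^r$. Since $\log\deg$ is Lipschitz on $\mathbb Z^r$, convergence along rational rays gives
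$$\log\deg a=\psi(a)+o(|a|)\qquad(a\in\mathbb Z^r). \tag{7.1}$$
Let $\Xi$ be the set of differentials of $\psi$ at its points of differentiability. These points are dense.

**Step 1. $|\Xi|\ge r+1$.** By Theorem A, $\psi$ is bounded below by a positive constant on $\mathbb Z^r\setminus\{0\}$. By Dirichlet's theorem, every ray from the origin passes arbitrarily close to nonzero lattice points. Since $\psi$ is Lipschitz, it is positive on $\mathbb R^r\setminus\{0\}$.

If $\Xi$ is finite, then $\psi=\max_{\chi\in\Xi}\chi$. Any $r$ linear forms on $\mathbb R^r$ are simultaneously nonpositive at some nonzero vector. So $|\Xi|\ge r+1$.

**Step 2. Approximate eigenclasses.** Let $\chi$ be the differential at $v$, and put $w(a)=e^{-\chi(a)}\deg a$. For a lattice cube $Q$, let $w(Q)$ be its total weight. Let $Q^+$ and $Q^-$ be the concentric cubes with radius increased and decreased by one. We claim that for every $\xi>0$ some cube satisfies
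$$w(Q^+\setminus Q^-)\le\xi\,w(Q).$$

Given $\zeta>0$, differentiability gives $t>0$ with $0\le\psi-\chi\le\zeta t$ on the cube of radius $2t$ about $v$. Let $n$ be large, and consider cubes centred at a lattice point nearest to $nv$. By (7.1), $|\log w|\le2\zeta tn$ on the cube of radius $\lfloor tn\rfloor$.

If the claim failed, increasing the radius by two would always multiply the weight by at least $1+\xi$. This would give
$$(1+\xi)^{tn/2-1}\le(2tn+1)^re^{4\zeta tn},$$
which is false for small $\zeta$ and large $n$. The claim follows.

For such a cube put
$$\beta=w(Q)^{-1}\sum_{a\in Q}e^{-\chi(a)}\,aH .$$
This is a nef $\mathbb R$-Cartier b-divisor with
$$\beta\cdot H^{d-1}=1,\qquad\beta\preceq dH,\qquad\pm\big(g_i\beta-e^{\chi(g_i)}\beta\big)\preceq d\,e^{\chi(g_i)}\xi H .$$

Let $\mathcal N$ be the cone of sequences of nef $\mathbb R$-Cartier b-divisors that are bounded above, for $\preceq$, by a multiple of $H$. Define intersection numbers on $\mathcal N$ as limits along a fixed nonprincipal ultrafilter. They are multilinear, nonnegative, monotone and $\Gamma$-invariant. The Hodge index theorem passes to the limit: after fixing $d-2$ factors in $\mathcal N$, the resulting bilinear form has at most one positive direction.

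Letting $\xi\to0$ above gives $\beta_\chi\in\mathcal N$ with $\beta_\chi\cdot H^{d-1}=1$. In every intersection product, $g_i\beta_\chi$ can be replaced by $e^{\chi(g_i)}\beta_\chi$.

**Step 3. $|\Xi|\le d$.** For $I\subset\Xi$ with $|I|\le d$, put $\beta_I=\prod_{\chi\in I}\beta_\chi$. We show by induction that $\beta_I\cdot H^{d-|I|}>0$. This is known for $|I|=1$.

Write $I=J\sqcup\{\chi,\chi'\}$ and $m=d-|I|$. Suppose that $\beta_I\cdot H^m=0$. For nef and big Cartier b-divisors $x_0,\dots,x_m$, put
$$p(x_0,\dots,x_m)=\frac{\beta_J\,\beta_\chi\,x_0\cdots x_m}{\beta_J\,\beta_{\chi'}\,x_0\cdots x_m}.$$
The numerator and denominator are positive by induction and monotonicity.

The form $q(y,z)=\beta_J\,x_1\cdots x_m\,y\,z$ satisfies $q(\beta_\chi,\beta_{\chi'})=0$. So it is positive semidefinite on the span of $\beta_\chi,\beta_{\chi'}$. Consider any finite-dimensional space containing these two vectors. Since $q$ has at most one positive direction there, they are proportional modulo its radical.

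Thus $p$ does not depend on $x_0$. By symmetry, $p$ is constant. On the other hand, invariance of intersection numbers gives
$$p(H,\dots,H)=e^{\chi(g_i)-\chi'(g_i)}\,p(g_iH,\dots,g_iH)$$
for every $i$. Hence $\chi=\chi'$, a contradiction. This completes the induction.

For $|I|=d$, the number $\beta_I$ is positive and invariant, so $\sum_{\chi\in I}\chi=0$. If $|\Xi|>d$, two such sets $I$ differing in one element would give a contradiction. So $|\Xi|\le d$.

**Conclusion.** Steps 1 and 3 give $r\le d-1$. Take $r$ maximal, so that $\Gamma/\Gamma_0\subset\mathbb Q^r$. The function $\psi$ is continuous on $\mathbb R^r$ and vanishes at $0$. By Theorem A it is bounded below by a positive constant on the nonzero elements of $\Gamma/\Gamma_0$. Hence this subgroup is discrete, and so it is free of rank $r$. ∎
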